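\documentclass[a4paper,leqno,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,lmodern,enumerate}
\usepackage[textwidth=14cm,textheight=22cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thmalph}{Theorem}
\newtheorem{coralph}[thmalph]{Corollary}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\ee}{\mathsf e}
\newcommand{\rr}{\mathsf r}
\newcommand{\GG}{\mathsf G}
\newcommand{\NN}{\mathsf N}
\DeclareMathOperator{\tor}{tor}
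\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sdet}{sdet}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\Vol}{Vol}

\title{The twisted Ruelle zeta function of an Anosov flow\\ and Reidemeister--Turaev torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a smooth Anosov flow on a closed manifold of any dimension, and any finite-dimensional complex representation of the fundamental group. We show that the leading coefficient at $0$ of the twisted Ruelle zeta function, corrected by the torsion of the finite-dimensional complex of resonant states, is the sign-refined Reidemeister--Turaev torsion. This proves the modified Fried conjecture of Bismut and Shen, and it proves Fried's formula whenever $0$ is not a resonance. In dimension three, the original conjecture holds for all transitive flows and fails for some non-transitive ones. We also obtain explicit formulas for orbisurfaces of variable negative curvature.
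\end{abstract}

\noindent{\small\textbf{Keywords} --- Anosov flow, Ruelle zeta function, Fried conjecture, Reidemeister--Turaev torsion.\\
\textbf{Mathematics Subject Classification (2020)} --- Primary: 37C30; Secondary: 37D20, 57Q10, 58J52.}

\section*{Introduction}

Let $X$ be a smooth Anosov vector field on a closed connected $n$-manifold $M$, with flow $\varphi_t$ and unstable bundle $E_u$ of rank $q$. Let $\rho\colon\pi_1(M)\to\GL(V_\rho)$ be a finite-dimensional complex representation. For $\RE s$ large, put
$$R(s;\rho)=\prod_{\gamma\text{ prime}}\det\big(\Id-\varepsilon_\gamma\rho(\gamma)e^{-s\ell(\gamma)}\big),\qquad \zeta(s)=R(s;\rho)^{(-1)^{q+1}}.$$
The product is over prime closed orbits, $\ell(\gamma)$ is the period, and $\varepsilon_\gamma=\pm1$ records whether $E_u$ is orientable along $\gamma$. These functions extend meromorphically to $\C$ \cite{GLP,DZ16}. Fried's conjecture predicts that $|\zeta(0)|$ is the Reidemeister torsion when $\rho$ is unitary and acyclic \cite{F87}.

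B\'enard, Frahm and Spilioti \cite{BFS} treated all irreducible $\rho$, unitary or not, for the geodesic flow of a hyperbolic orbisurface. If the fiber class $u$ acts non-trivially, they showed that $R(0;\rho)$ is the Reidemeister--Turaev torsion, times a sign given by a twisted Laplacian. If it acts trivially, they computed the leading term at $0$. Their tool, the Selberg trace formula, requires constant curvature. We prove the corresponding statement for every Anosov flow and every representation.

In this generality a correction term is needed. Let $\cC$ be the finite-dimensional space of generalized resonant states at $0$ of the Lie derivative on twisted forms. With the differential $d$ it computes $H_*(M;V_\rho)$, and the contraction $\iota=\iota_X$ is exact on it. These two differentials define a non-zero element $\tau(\cC,d,\iota)$ of the line $\det H_*(M;V_\rho)$; see Section~\ref{sec:prel}.

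\begin{thmalph}\label{A}
Let $\mathfrak e_X$ be the Euler structure of $X$. There is a homology orientation $\omega_X$ of $M$, depending only on $X$ and locally constant in $X$, such that for every $\rho$
\begin{equation}\label{main}\tag{A}
\Big(\lim_{s\to0}s^{-m}\zeta(s)\Big)\,\tau(\cC,d,\iota)=\tor(M,\rho,\mathfrak e_X,\omega_X)\qquad\text{in }\det H_*(M;V_\rho),
\end{equation}
where $m$ is the order of $\zeta$ at $0$. In particular, if $0$ is not a resonance, then $\rho$ is acyclic and
$$R(0;\rho)^{(-1)^{q+1}}=\tor(M,\rho,\mathfrak e_X,\omega_X)\in\C^\times.$$
\end{thmalph}

Nothing is assumed about transitivity, orientability or invariant volumes. Up to conventions of sign and duality, the left side of \eqref{main} is the \emph{Fried section} of Bismut and Shen \cite{BS}. If $|\det\rho|=1$, the right side has norm one for the Reidemeister metric, by the definition of that metric. So we obtain their conjecture.

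\begin{coralph}\label{B}
The modified Fried conjecture of \cite{BS} is true: for every Anosov vector field and every unimodular flat bundle, the Fried section has norm one.
\end{coralph}

In dimension three we can also settle the uncorrected statement.

\begin{coralph}\label{Cc}
Let $n=3$.
\begin{enumerate}
\item If $X$ is transitive and $\rho$ is unitary and acyclic, then $0$ is not a resonance, and $R(0;\rho)=\tor(M,\rho,\mathfrak e_X,\omega_X)$.
\item There are a non-transitive $X$ and an acyclic unitary character $\rho$ for which $|R(0;\rho)|$ takes every positive value under time changes of $X$.
\end{enumerate}
\end{coralph}

Finally we return to the setting of \cite{BFS}. Let $\cO$ be a closed orientable orbisurface of genus $g$ with cone points of orders $\nu_1,\dots,\nu_r$, and let $M$ be its unit tangent bundle. Let $u\in\pi_1(M)$ be the regular fiber and $c_j$ the exceptional fibers, so that $c_j^{\nu_j}=u$.

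\begin{coralph}\label{D}
Let $X$ generate the geodesic flow of any metric of negative curvature on $\cO$.
\begin{enumerate}
\item If $\Id-\rho(u)$ is invertible, then $\rho$ is acyclic and both sides of \eqref{main} equal
$$T(\rho)=\frac{\det(\Id-\rho(u))^{2g-2+r}}{\prod_{j=1}^r\det(\Id-\rho(c_j))}.$$
So $R(0;\rho)=T(\rho)$ whenever $0$ is not a resonance.
\item Let $a_1,\dots,a_{2g}$ be closed $1$-forms giving a basis of $H^1(\cO;\Z)$, viewed as functions on $M$. Put $\mathsf D_{ij}=\lim_{s\to0^+}\int_0^\infty e^{-st}\langle a_i\circ\varphi_{-t},a_j\rangle\,dt$, the inner product being that of the Liouville probability measure. For the trivial representation,
$$R(s;1)\sim_{s\to0}-\,\nu_1\cdots\nu_r\,|\chi(\cO)|\,\big(2\pi\operatorname{Area}(\cO)\big)^{2g-1}\det(\mathsf D)\;s^{2g-2}.$$
\end{enumerate}
\end{coralph}

\paragraph{Relation to previous results.}
Fried proved his formula for hyperbolic orbisurfaces \cite{F86}, and Shen completed its proof for locally symmetric spaces \cite{Sh}. For three-dimensional flows, the equality of absolute values was known for unitary $\rho$ under extra hypotheses. S\'anchez-Morgado \cite{SM} treated analytic transitive flows under a monodromy condition. Dang, Guillarmou, Rivi\`ere and Shen \cite{DGRS} treated volume-preserving flows, assuming that condition or $b_1(M)>0$. J\'ez\'equel and Zung \cite{JZ} treated smooth transitive flows on orientable manifolds, assuming that some $\rho(\gamma)$ does not have the eigenvalue $1$.

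In any dimension, \cite{DGRS} shows that $\zeta(0)$ is locally constant in $X$ as long as $0$ is not a resonance. Chaubet and Dang \cite{CD} introduced the correction by $\cC$ for contact flows, and proved that the ratio of the two sides of \eqref{main} is then locally constant on the space of acyclic representations. Humbert and Tao \cite{HT} used this, together with \cite{BFS}, to obtain Corollary~\ref{D}(1) up to sign for generic irreducible representations on smooth surfaces. Bismut and Shen \cite{BS} defined the corrected invariant for all Anosov flows and proved its invariance under deformation. Recently Becker and Lawton \cite{BL} disproved the uncorrected conjecture for geodesic flows of negatively curved $3$-manifolds.

Deformation arguments identify the invariant only for pairs $(X,\rho)$ that can be joined to a known example. We compute it directly.

\paragraph{Outline of the proof.}
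We choose small transversal discs meeting every orbit. Inside thin flow boxes around them, we change $X$ into a gradient-like field $Y$, whose Morse complex computes the torsion. The passage of $Y$ through the boxes, slightly smoothed, is an operator $S$ on the forms on the discs. Applying $S$ at every crossing destroys all closed orbits. As a result, $\zeta(s)^{-1}$ is the superdeterminant of $1+(1-S)G(s)$, where $G(s)$ sums the return maps of $X$. On the other hand, up to a term of finite rank, $S$ is chain homotopic to the identity. We turn this homotopy into a family of conjugate differentials. At $s=0$, the variation of the superdeterminant along the family cancels that of a finite-dimensional torsion, and the two ends of the family give the two sides of \eqref{main}.

Several ingredients are borrowed. The determinants are built with the triangular decomposition of Baladi and Tsujii \cite{BT}, which was applied to return maps in \cite{JZ}. The currents attached to $Y$ come from Harvey and Lawson \cite{HL}. Relating torsion to closed orbits and a Morse complex follows an idea of Hutchings and Lee \cite{HuL}.

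\paragraph{Organization of the paper.}
Section~\ref{sec:prel} recalls resonances and determinant lines, and fixes the discs. Section~\ref{sec:tor} expresses the torsion in terms of $S$, and Section~\ref{sec:det} does the same for $\zeta$. Section~\ref{sec:zeta} proves Theorem~\ref{A} and Corollaries~\ref{Cc} and~\ref{D}.

\section{Preliminaries}\label{sec:prel}

\subsection{Resonances}
Let $F$ be the flat bundle with holonomy $\rho$, and $o$ the orientation bundle of $M$. We write $\Omega_k$ for the smooth $(n-k)$-forms with values in $F\otimes o$. We view them as $k$-dimensional currents, with signs chosen so that $d$ is the boundary operator. Both $\Omega$ and the complex $\cD'(M)$ of all such currents compute $H_*(M;V_\rho)$. Degrees and parities refer to $k$. Brackets are supercommutators, and $\str$, $\sdet$ are the alternating sum of traces and the alternating product of determinants.

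Put $L=[d,\iota]$. Let $E_u^*$ and $E_s^*$ be the annihilators of $\R X\oplus E_u$ and $\R X\oplus E_s$, and let
$$\cA=\{w\in\cD'(M):\WF(w)\cap E_s^*=\emptyset\}.$$
We use the following facts; see \cite{DZ16,DG} for (R1) and (R2), and \cite{DR,BS} for (R3).
\begin{enumerate}[(R1)]
\item The resolvent $(L+s)^{-1}=\int_0^\infty e^{-st}\varphi_{t*}\,dt\colon\Omega\to\cD'(M)$ extends meromorphically to $\C$. Near $0$ it equals $\cR(s)+(L+s)^{-1}\Pi$, where $\cR$ is holomorphic and $\Pi$ is a projector of finite rank. On the range $\cC$ of $\Pi$, $L$ is nilpotent. Both $\cR(s)$ and $\Pi$ commute with $d$ and $\iota$, and $L\cR(0)=1-\Pi$. The wave front relation of $\Pi$ lies in $E_u^*\times E_s^*$. That of $\cR(0)$ lies in the union of this set, the diagonal, and the forward flow relation on $E_u^*\oplus E_s^*$. In particular both operators act on $\cA$.
\item Let $\cC^0=\cC\cap\ker\iota$ and $m_k=\dim\cC^0_k$. Let $\mathcal P_\gamma$ be the linearized Poincar\'e map of $\gamma$, and $\ell^\sharp(\gamma)$ its prime period. Then
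$$\zeta_k(s)=\exp\Big(-\sum_{\gamma}\frac{\ell^\sharp(\gamma)}{\ell(\gamma)}\,e^{-s\ell(\gamma)}\,\frac{\tr\rho(\gamma)\,\tr\Lambda^{k-1}\mathcal P_\gamma}{|\det(1-\mathcal P_\gamma)|}\Big),$$
summed over all closed orbits, extends to an entire function vanishing to order $m_k$ at $0$.
\item The map $\Pi\colon\Omega\to\cC$ is a quasi-isomorphism, and $\iota$ is exact on $\cC$.
\end{enumerate}
We say that $0$ is a resonance if $\cC\neq0$. Since $\det(1-\mathcal P_\gamma)$ has the sign $(-1)^q\varepsilon_\gamma$, we have $\zeta=\prod_k\zeta_k^{(-1)^k}$. We put $\zeta_k^*=\lim_{s\to0}s^{-m_k}\zeta_k(s)\ne0$.

\subsection{Determinant lines}
For a finite-dimensional chain complex $(C,\partial)$, let $\det C=\bigotimes_k(\det C_k)^{(-1)^k}$. Let $\phi_\partial\colon\det C\to\det H(C,\partial)$ be the canonical isomorphism \cite{KM}, with the signs of \cite{FT}.

Suppose that $C$ also carries an exact differential $\iota$ of degree $+1$. A graded complement of $\ker\iota$ determines an exact differential $\partial'$, with this complement as its image and $[\partial',\iota]=1$. We set
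$$\tau(C,\partial,\iota)=\phi_\partial\,\phi_{\partial'}^{-1}(1)\in\det H(C,\partial).$$
Two choices of $\partial'$ are conjugate by a unipotent map, so they give the same element. It has three properties.
\begin{enumerate}[(T1)]
\item For a graded automorphism $\Phi$, we have $\tau(C,\Phi\partial\Phi^{-1},\iota)=(\sdet\Phi)^{-1}\,\Phi_*\tau(C,\partial,\iota)$.
\item It is multiplicative in short exact sequences compatible with $\partial$ and $\iota$.
\item If $\iota\partial$ is invertible on $\ker\iota$, then $\partial$ is exact and $\tau(C,\partial,\iota)=\sdet(\iota\partial|_{\ker\iota})$.
\end{enumerate}
The first two are properties of $\phi$. For the third, take the complement $\partial(\ker\iota)$, and apply (T1) to $\partial'$ and the map equal to $1$ on $\ker\iota$ and to $\partial\iota$ on the complement.

\subsection{Cross-sections}\label{sub:sections}
Write covectors of $\R^{n-1}$ as $\xi=(\xi^+,\xi^-)\in\R^{n-1-q}\times\R^q$. Put $\|\xi\|=\max(|\xi^+|,|\xi^-|)$ and, for $\lambda>1$, $\Gamma_\pm=\{|\xi^\mp|\le\lambda|\xi^\pm|\}$. Given a transversal $\Sigma$, a \emph{return} is an orbit segment of length $\ell>0$ with both ends on $\Sigma$. It defines a local diffeomorphism $\kappa$ of $\Sigma$.

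\begin{lem}\label{sections}
There are $t_0,T_0>0$, $\lambda>1$, a transversal $\Sigma=\bigsqcup_i\Sigma_i$ and a compact set $\Delta=\bigsqcup_i\Delta_i$ with the following properties. The $\Sigma_i$ are finitely many open parallelepipeds, each in its own copy of $\R^{n-1}$, and $\Delta_i\subset\Sigma_i$ is a closed parallelepiped.
\begin{enumerate}[(i)]
\item The map $(t,y)\mapsto\varphi_t(y)$ embeds the closure of $U=(-3t_0,3t_0)\times\Sigma$. Every open orbit segment of length $T_0$ meets the interior of $\Delta$.
\item Over $\overline\Sigma$, $E_u^*\cap\Gamma_-=0$ and $E_s^*\cap\Gamma_+=0$.
\item Let $\kappa$ be a return with $\ell\le T_0$, and $\Lambda=(d\kappa)^{-T}$. If $\xi\in\Gamma_+\setminus0$, then $\Lambda\xi\notin\Gamma_-$ and $\|\Lambda\xi\|>\lambda^3\|\xi\|$. If $\xi\in\Gamma_-\setminus0$, then $\|\Lambda^{-1}\xi\|>\lambda^3\|\xi\|$.
\end{enumerate}
\end{lem}
\begin{proof}
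Start with finitely many disjoint transversal discs, a compact part of whose interior meets every orbit. Cover this part by the cubes of a fine grid. Enlarge these cubes by the factors $5/4$ and $3/2$ to get the $\Delta_i$ and $\Sigma_i$. They fall into $2^{n-1}$ families, each consisting of sets with disjoint closures. Push each family along the flow by its own small time, independent of the mesh. Then (i) holds with $t_0,T_0$ independent of the mesh, and every return has $\ell\ge6t_0$.

Take an adapted norm, for which the flow expands $E_u^*$ and contracts $E_s^*$ by a factor at least $\lambda^5>1$ in any time $\ge6t_0$. On $\Sigma_i$, use linear coordinates in which, at the centre, $E_u^*$ and $E_s^*$ are the two factors and their norms are Euclidean. As the mesh tends to $0$, the maps $\Lambda^{\pm1}$ in (iii) stay bounded, and they become uniformly close to block diagonal maps with these rates. This gives (ii) and (iii).
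\end{proof}

We trivialize $F\otimes o$ on each component of $U$, and give a $j$-form on $\Sigma$ the degree $n-j$. Let $\kappa_*$ denote push-forward combined with parallel transport. For $\chi\in C_c^\infty(\Sigma,[0,1])$ equal to $1$ near $\Delta$, put
$$G(s)=\sum_{\text{returns}}e^{-s\ell}\kappa_*,\qquad G_\chi(s)=\sum_{\text{returns}}e^{-s\ell}\prod_{y}(1-\chi(y))\,\kappa_*,$$
where $y$ runs over the intermediate points of the return on $\Sigma$. The first sum converges for $\RE s$ large. The second involves only returns with $\ell\le T_0$, so it is entire. Expanding $1=\prod_y\big(\chi(y)+1-\chi(y)\big)$ gives
\begin{equation}\label{GG}
G(s)=G_\chi(s)\big(1-\chi G_\chi(s)\big)^{-1}\qquad(\RE s\gg0).
\end{equation}

Fix functions $\theta_-\in C_c^\infty(-2t_0,-t_0)$ and $\theta_+\in C_c^\infty(t_0,2t_0)$ of integral $1$. For forms $x$ on $\Sigma$ and $w$ on $U$, set
$$\ee_\pm x=\theta_\pm(t)\,dt\wedge x,\qquad \Theta_\pm x=\Big(\int_{-\infty}^t\theta_\pm\Big)x,\qquad \rr_\pm w=\int\theta_\pm(t)\,w|_{\{t\}\times\Sigma}\,dt.$$
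We abbreviate $\ee=\ee_+$ and $\rr=\rr_-$. The maps $\ee_\pm$ are odd, the maps $\rr_\pm$ are even, and all of them supercommute with $d$. Moreover $[d,\Theta_\pm]=\ee_\pm$ and $\rr\ee=\rr_+\ee_-=0$. From the integral formula for the resolvent,
\begin{equation}\label{res}
\rr(L+s)^{-1}\iota\ee=\hat\theta(s)G(s),\qquad \hat\theta(s)=\int\theta_+e^{st}dt\int\theta_-e^{-st}dt,\qquad\hat\theta(0)=1.
\end{equation}

\section{Reidemeister torsion}\label{sec:tor}

\subsection{The Euler structure and the homology orientation}
Let $Z=[-t_0/2,t_0/2]\times\Delta$. Choose a smooth function $v\ge0$, supported in the interior of $Z$, with $\int_0^Tv\circ\varphi_t\,dt>0$ everywhere for some $T$. Then $f=\int_0^T(1-t/T)\,v\circ\varphi_t\,dt$ satisfies
$$Xf=\frac1T\int_0^Tv\circ\varphi_t\,dt-v,$$
so $Xf>0$ outside $\supp v$. Perturb $f$ inside $Z$ to a Morse function with distinct critical values. Choose a vector field $Y$, equal to $X$ outside a compact subset of the interior of $Z$, such that $Yf>0$ off the critical points and $Y$ is the standard gradient in Morse coordinates near them. After a perturbation inside $Z$, it is Morse--Smale \cite{Sm}.

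The unstable manifolds $W^u(p)$ of $Y$ are the cells of the Thom--Smale complex $(C,\partial)$, where $C=\bigoplus_pF_p$. The map $p\mapsto[W^u(p)]$ is a quasi-isomorphism into $\cD'(M)$ \cite{La,HL}. Here and below, $p$ also stands for a vector of $F_p$. Let $\partial_0$ be the part of $\partial$ that counts connecting orbits contained in $U$.

\begin{lem}\label{local}
The map $\partial_0$ is a differential, defined and exact over $\Z$. For the local flow of $Y$ in $U$, let $j^Y\colon(C,\partial_0)\to\cD'(U)$ be given by the unstable manifolds. Let $\pi^Y\colon\Omega_c(U)\to(C,\partial_0)$ be integration over the stable manifolds, and let $K^Y=\int_0^\infty\iota_Y\varphi^Y_{t*}\,dt\colon\Omega_c(U)\to\cD'(U)$. Then $j^Y$ and $\pi^Y$ are chain maps, and $[d,K^Y]=1-j^Y\pi^Y$.
\end{lem}
\begin{proof}
On a closed manifold, the convergence of $K^Y$ and these identities are the theorem of Harvey and Lawson \cite{HL}. Identify a component of $U$ with a flow box of the north--south flow on $S^n$, and insert $Y$ there. Outside $Z$, the only condition on $f$ is that it increase along the flow lines. So, after a change away from $Z$, it extends to a Lyapunov function on $S^n$. We get a Morse--Smale gradient with one more source and one more sink, whose orbits never return to the box. The two new points contribute nothing to the identities restricted to the box. They account for all of $H_*(S^n;\Z)$, so the remaining subquotient of the Morse complex is exact.
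\end{proof}

Fix an integral contraction $\eta$ of $\partial_0$, acting box by box, with $\eta^2=0$ and $[\partial_0,\eta]=1$.

We recall the Morse-theoretic form of Turaev's construction \cite{Tu,FT,BH}. Since $X=Y$ outside a disjoint union of balls, $\mathfrak e_X$ is represented by an Euler chain for $Y$ contained in these balls. (In this normalization, a circle $\gamma$ with its rotation field has torsion $\det(\Id-\rho(\gamma))^{-1}$, as in the computations of \cite{BFS}.) So our trivialization of $F$ over $U$, together with an ordering and orientation $\mathbf c$ of the cells, gives a basis $\mathbf c_\rho$ of $C$ in the class $\mathfrak e_X$. By definition,
$$\tor(M,\rho,\mathfrak e_X,\omega)=(\pm1)^{\dim V_\rho}\phi_\partial(\mathbf c_\rho),$$
where $\pm1$ is the sign of $\phi_\partial(\mathbf c)\in\det H_*(M;\R)$ relative to $\omega$.

As $\partial_0$ is exact over $\Z$, we may choose $\mathbf c$ with $\phi_{\partial_0}(\mathbf c)=1$. Then also $\phi_{\partial_0}(\mathbf c_\rho)=1$. We \emph{define} $\omega_X$ to be the orientation given by $\phi_\partial(\mathbf c)$. Thus
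\begin{equation}\label{tor}
\tor(M,\rho,\mathfrak e_X,\omega_X)=\tau(C,\partial,\eta).
\end{equation}
Once \eqref{main} is proved, its case $\rho=1$ shows that $\omega_X$ does not depend on our choices. For $X'$ close to $X$ we can keep $\Sigma$ and $f$, and add $X'-X$ to $Y$ away from its zeros. This changes neither $\partial$ nor $\partial_0$, so $\omega_X$ is locally constant.

\subsection{The passage through a flow box}
Put $S_0=\rr_+K^Y\ee_-$, $\alpha_0=\pi^Y\ee_-$ and $\beta_0=\rr_+j^Y$. Orbits over $\Sigma\setminus\Delta$ are straight. Hence $S_0-1$, $\alpha_0$ and $\beta_0$ have kernels supported over $\Delta$. By Lemma~\ref{local}, $\alpha_0$ and $\beta_0$ supercommute with the differentials, and $[d,S_0]=-\beta_0\alpha_0$. So $S_0+\beta_0\eta\alpha_0$ is a chain map.

We now smooth these operators. Let $P_0$ be convolution on $\R^{n-1}$ with a mollifier $\varrho$ of small support. Writing $\mathsf t_v$ for translation by $v$, put
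$$h_0=\int\varrho(v)\int_0^1\iota_v\,(\mathsf t_{\sigma v})_*\,d\sigma\,dv.$$
This is a pseudodifferential operator of order $-1$ with $[d,h_0]=1-P_0$. Take $\chi_0\in C_c^\infty(\Sigma)$ equal to $1$ near $\Delta$, and set $h=\chi_0h_0$ and $P=1-[d,h]$. If the support of $\varrho$ is small, then $h$ and $1-P$ have compactly supported kernels close to the diagonal, and $P=P_0$ near $\Delta$. Define
$$S=PS_0P,\qquad\alpha=\alpha_0P,\qquad\beta=P\beta_0,\qquad Q=1-S.$$
The maps $\alpha$ and $\beta$ have smooth compactly supported kernels.

\begin{lem}\label{H}
We have $Q=[d,H]+\beta\eta\alpha$, where $H$ is a pseudodifferential operator of order $-1$ with compactly supported kernel.
\end{lem}
\begin{proof}
We have $Q-\beta\eta\alpha=[d,h(1+P)]+P(1-S_0-\beta_0\eta\alpha_0)P$. The last term is a chain map with a smooth compactly supported kernel. On each $\Sigma_i\times\Sigma_i$, this kernel is a closed form of degree $n-1<2(n-1)$. By the Poincar\'e lemma with compact supports, it is the kernel of some $[d,H']$, with $H'$ smooth and compactly supported.
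\end{proof}

From now on $\chi$ equals $1$ near $\Delta$ and near the supports, in both variables, of $h,H,\alpha,\beta$. Put $S_\chi=\chi-Q=S-(1-\chi)$ and $f_\pm=f(\pm t_0,\cdot)$.

Choose $\epsilon>0$ such that $f$ increases by at least $2\epsilon$ along each flow line in the strip $t_0/2\le t\le t_0$. Take $\varrho$ so concentrated that, for each $t$, $f(t,\cdot)$ varies by less than $\epsilon/4$ over the distances by which $h$ and $P$ move supports. Since $f$ increases along $Y$:
\begin{enumerate}[(C1)]
\item The kernel of $S_\chi$ is supported in $\{(y',y):f_+(y')\ge f_-(y)+\epsilon\}$, and $\beta p$ is supported in $\{f_+\ge f(p)+\epsilon\}$.
\item The returns in $G_\chi(s)$ avoid $Z$ between their two ends. So the kernel of $G_\chi(s)$ is supported in $\{(y',y):f_-(y')\ge f_+(y)\}$.
\end{enumerate}
Therefore each application of $S_\chi G_\chi(s)$ raises the minimum of $f_+$ on the support by at least $\epsilon$. In particular, this operator is nilpotent.

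\subsection{A model for the Morse complex}
On $\Omega\oplus C$, let $D_0=d\oplus\partial_0$ and
$$\NN=\ee H\rr+\eta\alpha\rr-\ee\beta\eta,$$
each term being zero on the summand where it is not defined. From $\rr\ee=0$ and $\eta^2=0$ we get $\NN^2=0$. For $z\in\C$, put $g_z=1+z\NN$ and $D_z=g_zD_0g_z^{-1}$. Expanding gives
\begin{equation}\label{Dz}
D_z(w,c)=\big(dw+\ee(Q_z\rr w-z\beta c),\ \partial_0c-z\alpha\rr w\big),\qquad Q_z=z[d,H]+z^2\beta\eta\alpha.
\end{equation}
Note that $Q_1=Q$. Since $\partial_0$ is exact, $g_1\colon\Omega\to(\Omega\oplus C,D_1)$ is a quasi-isomorphism. We use it to identify the homology of $D_1$ with $H_*(M;V_\rho)$.

\begin{prop}\label{model}
There are a differential $\tilde\partial$ on $C$ and a quasi-isomorphism
$$J\colon(C,\tilde\partial)\to(\Omega\oplus C,D_1),\qquad Jc=(w(c),c),\qquad\iota w(c)=0,$$
such that $J_*\tau(C,\tilde\partial,\eta)=\tor(M,\rho,\mathfrak e_X,\omega_X)$.
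\end{prop}
\begin{proof}
\emph{Step 1: the map $J$.} Consider the pairs $(w,c)$ such that $\iota$ kills both $w$ and the first component of $D_1(w,c)$. They form a subcomplex. With $x=\rr w$, the conditions read $\iota w=0$ and $Lw=\iota\ee(\beta c-Qx)$. They say that $w$ is invariant under the flow outside $U$, and that in $U$
$$w=x+\Theta_+(\beta c-Qx).$$
The outgoing value of $w$ is thus $(1-\chi)x+x'$, where $x'=\beta c+S_\chi x$. Every backward orbit meets $\{\chi=1\}$ within time $T_0$. So $x'$ determines a unique smooth $w$, and $x=G_\chi(0)x'$. The remaining equation $x'=\beta c+S_\chi G_\chi(0)x'$ has exactly one solution, by nilpotency. Hence the subcomplex projects isomorphically onto $C$. This defines $J$ and $\tilde\partial$.

\emph{Step 2: a map to currents.} Define operators with values in the currents compactly supported in $U$ by
$$A=(1-\Theta_+)(K^Y\ee_-P-\Theta_-)-\ee_-h-\ee hS_0P,\qquad B=(1-\Theta_+)j^Y-\ee h\beta_0.$$
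For $t>t_0$, the currents in the ranges of $K^Y\ee_-$ and $j^Y$ are pulled back from $\Sigma$. Therefore
\begin{align*}
[d,(1-\Theta_+)(K^Y\ee_-P-\Theta_-)]&=\ee(1-S_0P)-\ee_-(1-P)-(1-\Theta_+)j^Y\alpha,\\
[d,-\ee_-h]&=\ee_-(1-P),\\
[d,-\ee hS_0P]&=\ee(1-P)S_0P+\ee h\beta_0\alpha.
\end{align*}
The sum is $[d,A]=\ee Q-B\alpha$. Similarly $[d,B]=-\ee\beta_0+\ee(1-P)\beta_0=-\ee\beta$. By \eqref{Dz},
$$\Xi(w,c)=w+A\rr w+Bc$$
is a chain map from $(\Omega\oplus C,D_1)$ to $\cD'(M)$.

Let $w\in\Omega_k$ be closed. Then $\Xi g_1w-w=(\ee H+A+B\eta\alpha)\rr w$ is a cycle with compact support in a disjoint union of balls. It is a boundary if $k>0$. It is zero if $k=0$, because then $\rr w=0$. So $\Xi$ induces the identity of $H_*(M;V_\rho)$.

\emph{Step 3: the filtration by $f$.} Take $c=p$ in Step 1. By (C1) and (C2), $x'$ is supported in $\{f_+\ge f(p)+\epsilon\}$. Hence $f\ge f(p)+\epsilon$ on the support of $w$ outside $U$, and on $(-3t_0,-t_0]\times\supp x$. Outside $U$ we have $\Xi Jp=w$. In $U$,
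$$\Xi Jp=(1-\Theta_-)x-\ee_-hx+(1-\Theta_+)(K^Y\ee_-Px+j^Yp)+(\Theta_+P-\ee h)(S_0Px+\beta_0p).$$
Every term except $(1-\Theta_+)j^Yp$ is supported in $\{f\ge f(p)+\epsilon/2\}$. That term agrees with $[W^u(p)]$ outside this set. So
\begin{equation}\label{filt}
\supp\big(\Xi Jp-[W^u(p)]\big)\subset\{f\ge f(p)+\epsilon/2\}.
\end{equation}
Likewise, $\tilde\partial p=\partial_0p-\alpha x$ involves only critical points above $p$.

Filter $C$ by critical values. Filter $\cD'(M)$ by the currents with compact support in $\{f>b\}$, with one level $b$ just above each critical value. By Morse theory, $p\mapsto[W^u(p)]$ is a quasi-isomorphism on each graded piece. By \eqref{filt}, $\Xi J$ is filtered and induces the same maps on the graded pieces. Hence $\Xi J$, and so $J$, is a quasi-isomorphism. Moreover, by induction on the filtration, $\Xi J$ lifts up to filtered homotopy to a filtered chain map $(C,\tilde\partial)\to(C,\partial)$. This lift is the identity on the graded pieces, so it is unipotent. Now apply (T1) and \eqref{tor}.
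\end{proof}

\section{Determinants of return operators}\label{sec:det}

\subsection{An algebra with a determinant}
This subsection adapts \cite{BT}. Choose smooth real functions $\psi_a$, $a\in\Z$, on $\R^{n-1}$ with $\sum_a\psi_a^2=1$. We take $\psi_0$ supported in $\{\|\xi\|\le\lambda\}$. For $a\ge1$, we take $\psi_{\pm a}(\xi)=\psi_{\pm1}(\lambda^{1-a}\xi)$, supported in $\Gamma_\pm\cap\{\lambda^{a-1}\le\|\xi\|\le\lambda^{a+1}\}$. We arrange that $\sum_{|a|\le N}\psi_a^2=\psi_0^2(\lambda^{-N}\,\cdot)$. The $\psi_a$ act as Fourier multipliers.

Let $\cH$ be the space of currents $x$ on the copies of $\R^{n-1}$ such that $\|\psi_ax\|_{L^2}$ grows at most exponentially as $a\to+\infty$, and decays faster than any exponential as $a\to-\infty$. Elements of $\cH$ have wave front set in $\Gamma_+$. A compactly supported current whose wave front set misses $\Gamma_-$ lies in $\cH$.

Let $\cI$ be the set of operators $T$, with kernel compactly supported in $\Sigma\times\Sigma$, whose blocks $T_{ab}=\psi_aT\psi_b$ on $L^2$ satisfy
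\begin{equation}\label{blocks}
\|T_{ab}\|\le C\lambda^{C(a-b)}\quad(a>b),\qquad\|T_{ab}\|_{\rm tr}\le C_N\lambda^{-N(|a|+|b|)}\quad(a\le b)
\end{equation}
for some $C$ and all $N$. A family in $\cI$ is \emph{holomorphic} if its blocks are, with locally uniform constants. We allow an extra finite-dimensional summand, placed in the block $a=0$.

\begin{lem}\label{algebra}
The set $\cI$ is an algebra acting on $\cH$, and $\tr T=\sum_a\tr T_{aa}$ is a trace on it. There is a multiplicative function $\det(1+T)$, holomorphic in holomorphic families, whose logarithmic derivative is $\tr\big(\dot T(1+T)^{-1}\big)$. If $\det(1+T)\neq0$, then $(1+T)^{-1}\in1+\cI$, holomorphically in families.
\end{lem}
\begin{proof}
We have $(TT')_{ab}=\sum_cT_{ac}T'_{cb}$. If $a\le b$, each term has a rapidly decaying factor, or two, whose indices dominate $|a|,|b|,|c|$. If $a>b$, the terms with $b<c<a$ obey an exponential bound in $a-b$, and the others have a rapidly decaying factor. So $TT'\in\cI$. The same estimates give the action on $\cH$, and the absolute convergence needed for $\tr TT'=\tr T'T$.

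Split the matrix $\mathbf T=(T_{ab})$ as $\mathbf n+\mathbf k$, where $\mathbf n$ is the part with $a>b$. Consider the Hilbert space of sequences with norm $\big(\sum_a\lambda^{-2Na}\|x_a\|^2\big)^{1/2}$. For $N$ large, $\|\mathbf n\|<1$ and $\mathbf k$ is of trace class. Put $\mathbf w_0=(1+\mathbf n)^{-1}$, and define $\det(1+T)$ as the Fredholm determinant of $1+\mathbf w_0\mathbf k$. Strictly triangular matrices have zero diagonal blocks, which gives the formula for the derivative. This formula implies independence of $N$ and multiplicativity.

If the determinant is not zero, then $\mathbf w=(1+\mathbf T)^{-1}$ is bounded, and
$$\mathbf w=\mathbf w_0-\mathbf w_0\mathbf k\mathbf w_0+\mathbf w_0(\mathbf k\mathbf w\mathbf k)\mathbf w_0.$$
Both $\mathbf w_0-1$ and $\mathbf k\mathbf w\mathbf k$ satisfy \eqref{blocks}, so $\mathbf w-1$ does too. As $\mathbf w-1=-\mathbf T+\mathbf T\mathbf w\mathbf T$, it is the matrix of an operator with compactly supported kernel.
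\end{proof}

The trace is the limit of the pairings of the kernel with a mollified diagonal:
\begin{equation}\label{flat}
\tr T=\lim_{N\to\infty}\tr\big(\psi_0^2(\lambda^{-N}\,\cdot)\,T\big).
\end{equation}
So it vanishes if the kernel vanishes near the diagonal. It is the usual trace on operators of finite rank, and it is the Atiyah--Bott sum over fixed points for a weighted return map. Since Fourier multipliers commute with $d$, the supertrace of $[d,T]$ defined by \eqref{flat} is zero. We write $\det_k$ for the determinant in degree $k$.

\subsection{The zeta function as a determinant}
Fix $\chi'\in C_c^\infty(\Sigma)$ equal to $1$ near $\supp\chi$. Whenever an operator on $\Sigma$ is regarded as an element of $\cI$, it is tacitly composed on the right with $\chi'$.

\begin{lem}\label{inI}
Let $\Psi$ be a pseudodifferential operator of order $\le0$ on $\Sigma$ with compactly supported kernel. Then $\Psi G_\chi(s)$ is an entire family in $\cI$. Also, $\cI$ contains every operator $x\mapsto\langle x,v'\rangle v$ with $v,v'$ compactly supported, $\WF(v)\subset E_u^*$ and $\WF(v')\subset E_s^*$.
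\end{lem}
\begin{proof}
By a partition of unity, $\Psi G_\chi(s)$ is a finite sum of operators $\Psi\kappa_*b_s$, where $b_s$ is smooth, compactly supported and entire in $s$. Each of them is bounded on $L^2$, which gives the first bound in \eqref{blocks}. Its kernel on the Fourier side is
$$\int e^{i(\langle\xi',y\rangle-\langle\xi,\kappa(y)\rangle)}\,b(y,\xi)\,dy,$$
where $b$ is a symbol of order $0$ with compact support in $y$. Let $\xi\in\supp\psi_a$ and $\xi'\in\supp\psi_b$, with $a\le b$ and $(a,b)\ne(0,0)$. We use Lemma~\ref{sections}(iii). If $b>0$, then $\Lambda\xi'$ lies outside $\Gamma_-$ and has norm $>\lambda^{b+2}$, while $\xi$ lies in $\Gamma_-$ or has norm $\le\lambda^{b+1}$. If $b\le0$, then $\|\Lambda^{-1}\xi\|>\lambda^{|a|+2}$, while $\|\xi'\|\le\lambda^{|a|+1}$. In both cases the gradient $\xi'-\Lambda^{-1}\xi$ of the phase is bounded below by a fixed multiple of $|\xi|+|\xi'|$. Integrating by parts, all Schwartz seminorms of the block decay faster than any power of $\lambda^{-|a|-|b|}$. So does its trace norm.

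For the last assertion, Lemma~\ref{sections}(ii) shows that $\psi_av$ decays rapidly for $a<0$, and $\psi_bv'$ for $b>0$. Both grow at most exponentially on the other side. This implies \eqref{blocks}.
\end{proof}

\begin{prop}\label{zetadet}
For $\Psi$ as above, $\Psi G(s)$ extends to a meromorphic family in $\cI$, and
$${\det}_k\big(1+QG(s)\big)=\zeta_k(s)^{-1}.$$
\end{prop}
\begin{proof}
For $\RE s$ large, expand $-\log\det_k(1-\chi G_\chi(s))=\sum_{j\ge1}j^{-1}\tr(\chi G_\chi(s))^j$ over closed orbits. An orbit $\gamma$ contributes its term in the sum defining $\zeta_k$, multiplied by
$$\sum_{I\neq\emptyset}\ \prod_{y\in I}\chi(y)\prod_{y\notin I}(1-\chi(y))=1-\prod_y(1-\chi(y))=1.$$
Here $I$ runs over the subsets of the set of crossings of $\gamma$ with $\Sigma$. So $\det_k(1-\chi G_\chi(s))=\zeta_k(s)$. By \eqref{GG} and Lemma~\ref{algebra}, $\Psi G(s)$ is meromorphic, and
$$\big(1+QG(s)\big)\big(1-\chi G_\chi(s)\big)=1-S_\chi G_\chi(s).$$
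By (C1) and (C2), the kernels of all powers of $S_\chi G_\chi(s)$ vanish near the diagonal. Their traces are zero, so the right side has determinant $1$.
\end{proof}

\section{The twisted Ruelle zeta function at zero}\label{sec:zeta}

\subsection{The leading coefficient}
For $\mu\ne0$, define operators on $\cA$ by
$$K=\iota\cR(0)+\iota(L+\mu)^{-1}\Pi,\qquad\pi=\mu(L+\mu)^{-1}\Pi,$$
and put $\GG=\rr K\ee$. Then $[d,K]=1-\pi$, and $K$ vanishes on $\ker\iota$. Since $L$ is null-homotopic on $\cC$, the maps $\pi$ and $\Pi$ induce the same map on homology.

Let $G_{\rm reg}(s)=\rr\cR(s)\iota\ee$. By \eqref{res}, this is the regular part of $\hat\theta(s)G(s)$ at $0$. By Cauchy's formula, $\Psi G_{\rm reg}(s)$ is a holomorphic family in $\cI$. Lemma~\ref{inI} then shows that $\Psi\GG\in\cI$.

\begin{lem}\label{leading}
For small $\mu\neq0$ and every $k$, we have $\det_k(1+Q\GG)\ne0$ and
$${\det}_k(1+Q\GG)\cdot\det\Big(L+\iota\pi\ee(1+Q\GG)^{-1}Q\rr\Big)\Big|_{\cC^0_k}=1/\zeta_k^*.$$
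\end{lem}
\begin{proof}
On $\cH\oplus\cC^0$, consider
$$\mathsf M(s,\mu)=\begin{pmatrix}1+\hat\theta(s)^{-1}QG_{\rm reg}(s)&\hat\theta(s)^{-1}Q\rr\\-\Pi\iota\ee&L+\mu\end{pmatrix}.$$
This family in $1+\cI$ is holomorphic near $(0,0)$. Take the Schur complement of the lower right entry. By \eqref{res} and Proposition~\ref{zetadet},
$${\det}_k\mathsf M(s,s)=s^{m_k}{\det}_k(1+QG(s))=s^{m_k}/\zeta_k(s).$$
Hence $\det_k\mathsf M(0,0)=1/\zeta_k^*$. In the same way $\det_k\mathsf M(0,\mu)=\mu^{m_k}\det_k(1+Q\GG)$, and this is not zero for small $\mu\neq0$.

In $\mathsf M(0,0)$, add to the first column the second one composed on the right with $(L+\mu)^{-1}\Pi\iota\ee$. The result is
$$\begin{pmatrix}1+Q\GG&Q\rr\\-\iota\pi\ee&L\end{pmatrix}.$$
The Schur complement of its upper left entry gives the formula.
\end{proof}

We fix such a $\mu$.

\subsection{Deformation of the differential}
The operators $\NN$ and $D_z$ also act on $\cB=\cA\oplus C$. Let $E=\cC\oplus C$, with inclusion $j\colon E\to\cB$. Extend $K$ by $0$ on $C$, and $\pi$ by the identity. Then $[D_0,K]=1-j\pi$. Put $\delta_z=D_z-D_0$.

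Let $O$ be the set of $z$ such that $\det_k(1+Q_z\GG)\ne0$ for all $k$. It contains $0$ and $1$, and its complement in $\C$ is discrete.

\begin{lem}
For $z\in O$, the operator $1+\delta_zK$ is bijective on $\cB$.
\end{lem}
\begin{proof}
We have $\delta_zK=(\ee Q_z-z\alpha)\rr K$. So it suffices to invert $1+T$, where $T=Q_z\GG$, on the space $\mathcal S$ of currents supported in $\supp\chi$ whose wave front set misses $E_s^*$.

By Lemma~\ref{sections}(ii), $\mathcal S$ contains the elements of $\cH$ supported in $\supp\chi$. On these, the definitions of $T$ by wave front sets and by blocks agree, as both are limits of $T$ applied to mollifications. By Lemma~\ref{algebra}, $1+T$ is bijective on this subspace.

Let $x\in\mathcal S$. The operator $Q_z$ is pseudodifferential. So by (R1), $\WF(T^Nx)$ lies in the union of $E_u^*$ and the images of $\WF(x)$ under returns with $\ell\ge6Nt_0$. By hyperbolicity, this set misses $\Gamma_-$ for large $N$. Thus $T^Nx\in\cH$. Injectivity follows, and the inverse is
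$$x\mapsto\sum_{i<N}(-T)^ix+(1+T)^{-1}(-T)^Nx.\qedhere$$
\end{proof}

For $z\in O$, put
$$K_z=K(1+\delta_zK)^{-1},\quad\pi_z=\pi(1+\delta_zK)^{-1},\quad j_z=j-K_z\delta_zj,\quad D_z^E=D_0+\pi_z\delta_zj.$$
The homological perturbation lemma \cite{Cr} is the algebraic statement that $D^E_z$ is a differential on $E$, that $\pi_z$ and $j_z$ are chain maps for $D_z$ and $D_z^E$, and that
\begin{equation}\label{hpl}
[D_z,K_z]=1-j_z\pi_z.
\end{equation}
All these operators are given by explicit formulas in $(1+Q_z\GG)^{-1}$, so the finite-dimensional quantities below are holomorphic on $O$. Note that $K_z$ vanishes on $C$ and takes values in $\cA$. Also
$$\GG_z:=\rr K_z\ee=\GG(1+Q_z\GG)^{-1}.$$

\begin{prop}\label{deform}
There is a graded automorphism $\Phi$ of $E$ such that
$$D^E_1=\Phi D_0\Phi^{-1},\qquad\sdet\Phi=\sdet(1+Q\GG),$$
and such that $\pi_1g_1v$ is homologous to $\Phi\pi v$ for every closed $v\in\Omega$.
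\end{prop}
\begin{proof}
Put $n_z=\pi_z\NN j_z\in\operatorname{End}(E)$. Along a path from $0$ to $1$ in $O$, solve $\dot\Phi_z=n_z\Phi_z$ with $\Phi_0=1$, and let $\Phi=\Phi_1$. Since $\dot D_z=[\NN,D_z]$, we have
$$\dot D^E_z=\pi_z\dot D_zj_z=[n_z,D^E_z].$$
So $D_z^E=\Phi_zD_0\Phi_z^{-1}$. Next, $\dot\pi_z=-\pi_z[\NN,D_z]K_z$ and $\dot g_z=\NN g_z$. With \eqref{hpl} and $D_zg_zv=0$, this gives
$$\frac{d}{dz}(\pi_zg_zv)=n_z\pi_zg_zv+D^E_z(\pi_z\NN K_zg_zv).$$
Hence the $D_0$-homology class of $\Phi_z^{-1}\pi_zg_zv$ is constant.

It remains to show that $\str n_z=\frac d{dz}\log\sdet(1+Q_z\GG)$, that is,
\begin{equation}\label{key}
\str n_z=\str([d,H]\GG_z)+2z\str(\beta\eta\alpha\GG_z).
\end{equation}
Write $\NN=\ee H\rr+\NN'$. From $\rr\ee=0$ we get $\rr D_z=d\rr$ and $D_z\ee=-\ee d$. So \eqref{hpl} yields $[d,\GG_z]=-\rr j_z\pi_z\ee$. We now use $\str[d,H\GG_z\chi']=0$. The term containing $d\chi'$ has a kernel vanishing near the diagonal, so
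$$\str([d,H]\GG_z)=\str(H[d,\GG_z])=-\str\big((H\rr j_z)(\pi_z\ee)\big)=\str(\pi_z\ee H\rr j_z).$$
In the last step both factors are odd and of finite rank.

The operator $\NN'$ has finite rank and exchanges the two summands of $\cB$, so its supertrace is zero. By \eqref{hpl},
$$\str(\pi_z\NN'j_z)=-\str(\NN'[D_z,K_z])=-\str([\NN',D_z]K_z).$$
Since $[\ee H\rr,D_z]=\ee[d,H]\rr$, formula \eqref{Dz} gives
$$[\NN',D_z]=-\alpha\rr-\ee\beta+2z\,\ee\beta\eta\alpha\rr.$$
Composed with $K_z$, the first term maps $\cA$ to $C$ and vanishes on $C$, and the second is zero. Moving the odd map $\ee$ in the third, we get $\str(\pi_z\NN'j_z)=2z\str(\beta\eta\alpha\GG_z)$. This proves \eqref{key}.
\end{proof}

\subsection{Fried's conjecture}

\begin{proof}[Proof of Theorem~\ref{A}]
Identify the homology of $(E,D_1^E)$ with $H_*(M;V_\rho)$ by $\pi_1g_1$. We compute $\tau_1=\tau(E,D^E_1,\iota\oplus\eta)$ in two ways.

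First, $\tau(C,\partial_0,\eta)=1$. So Proposition~\ref{deform}, (T1) and (T2) give
\begin{equation}\label{first}
\tau_1=\sdet(1+Q\GG)^{-1}\,\tau(\cC,d,\iota).
\end{equation}

Second, take $J$ from Proposition~\ref{model}. Since $\iota w(c)=0$, we have $KJ=0$. So the chain map $\pi_1J\colon(C,\tilde\partial)\to(E,D^E_1)$ is $c\mapsto(\pi w(c),c)$, and $\pi w(c)\in\cC^0$. Conjugate $D_1^E$ by the unipotent map $(x,c)\mapsto(x-\pi w(c),c)$. Then $(C,\tilde\partial)$ becomes a subcomplex, and the quotient is $\cC$ with some differential $d'$.

The map $d'$ differs from the $\cC\to\cC$ block of $D^E_1$ by a map with values in $\cC^0$. By \eqref{Dz}, that block is $d+\pi\ee(1+Q\GG)^{-1}Q\rr$. Therefore
$$\iota d'=L+\iota\pi\ee(1+Q\GG)^{-1}Q\rr\qquad\text{on }\cC^0.$$
This is invertible by Lemma~\ref{leading}. Properties (T1)--(T3) and Proposition~\ref{model} now give
\begin{equation}\label{second}
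\tau_1=\sdet(\iota d'|_{\cC^0})\,\tor(M,\rho,\mathfrak e_X,\omega_X).
\end{equation}
By Lemma~\ref{leading}, the product $\sdet(1+Q\GG)\sdet(\iota d'|_{\cC^0})$ is the inverse of $\prod_k(\zeta^*_k)^{(-1)^k}=\lim_{s\to0}s^{-m}\zeta(s)$. Comparing \eqref{first} and \eqref{second} proves \eqref{main}.
\end{proof}

\subsection{Dimension three}

\begin{proof}[Proof of Corollary~\ref{Cc}]
(1) We first show that $\cC_0=0$. The elements of $\Omega_0$ are $F$-valued densities, and $\varphi_{t*}$ preserves their total variation because $F$ is unitary. So the pole of the resolvent at $0$ is at most simple, and
$$\Pi w=\lim_{s\to0^+}s\int_0^\infty e^{-st}\varphi_{t*}w\,dt.$$
The same averages of $|w|$ converge to a multiple of the SRB measure $\nu$ \cite{BR}. Hence $\Pi w=\sigma\nu$, where $\sigma$ is a bounded measurable section of $F$ invariant under the flow.

We apply Hopf's argument. The section $\sigma$ is an $L^1$ limit of Birkhoff averages of continuous sections. So, off a null set, it is parallel along local stable and unstable leaves. The measure $\nu$ has full support and local product structure, so $\sigma$ agrees almost everywhere with a parallel section. As $F$ is unitary and acyclic, $\sigma=0$.

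By duality, the same argument for $-X$ and $F^*\otimes o$ gives $\cC_3=0$. Then $\iota\colon\cC_1\to\cC_2$ is bijective because $\iota$ is exact, and $d\colon\cC_2\to\cC_1$ is bijective because $\rho$ is acyclic. So $L=\iota d$ is both bijective and nilpotent on $\cC_2$. Hence $\cC=0$, and Theorem~\ref{A} applies.

(2) We use the flow of Franks and Williams \cite{FW} for the matrix $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)^2$. Deform $A$ on the $2$-torus so that $0$ becomes a source, and suspend. From the mapping torus $T_A$, remove a tubular neighbourhood of the repelling orbit. This leaves a manifold $N$ containing a hyperbolic attractor. The flow lives on the double $M=N_1\cup N_2$ of $N$, and it is the reversed suspension on $N_2$. Its closed orbits lie in the attractor in $N_1$ and the repeller in $N_2$. They all have $\varepsilon_\gamma=1$.

Take a non-trivial character of $\Z^2/(A-1)\Z^2\cong\Z/5$, and extend it to $H_1(T_A)$ by the value $1$ on the orbit of $0$. It is non-trivial on the fiber, so it is acyclic on $T_A$. It is trivial on $\partial N$. Let $\rho$ be this character on $N_2$ and the trivial one on $N_1$. Over $\C$, the map $H_*(\partial N_1)\to H_*(N_1)$ is the same as for the solid torus that was removed. By Mayer--Vietoris, $\rho$ is acyclic on $M$.

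Change time so that the roof is a constant $a>0$ near the attractor and $b>0$ near the repeller. We apply the Lefschetz formula on the torus, where the source has index $1$ and the other periodic points have index $-1$. It shows that the attractor has $\tr A^i-1$ points of period dividing $i$. Its twisted version shows that the sum of $\rho$ over such points in the repeller is $1$. Therefore
$$R(s;\rho)=\frac{\det(1-e^{-as}A)}{1-e^{-as}}\,(1-e^{-bs}),\qquad R(0;\rho)=-5\,\frac ba.\qedhere$$
\end{proof}

\subsection{Orbisurfaces}

\begin{proof}[Proof of Corollary~\ref{D}]
A conformal segment of negatively curved metrics joins the given metric to a hyperbolic one. Along it, $\mathfrak e_X$ and $\omega_X$ do not change.

(1) Torsion is multiplicative along a composition series, so we may assume that $\rho$ is irreducible. By \cite[Theorem 2.3.1]{BFS}, $\rho$ is acyclic and its torsion is $T(\rho)$ for a certain homology orientation. So the right side of \eqref{main} is $\varsigma^{\dim V_\rho}T(\rho)$, with a sign $\varsigma$ independent of $\rho$. Suppose that $\dim V_\rho$ is odd; we must show that $\varsigma=1$.

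The scalar $\rho(u)\neq1$ is a root of unity \cite[Lemma 1.2.1]{BFS}. Reduce $\rho$ modulo a suitable maximal ideal of the ring generated by its entries. We get an odd-dimensional modular representation of a finite quotient of $\pi_1(M)$, in which $u$ is a scalar $\ne1$ of order prime to the characteristic. Its class is an integral combination of reductions of irreducible complex representations \cite[Theorem 33]{Se}, and we may keep only those on which $u$ acts by the corresponding scalar. One of them, $\rho'$, has odd dimension. It is unitary, and $\rho'(u)\neq\Id$.

For the hyperbolic metric, the twisted Laplacian of \cite{BFS} associated with $\rho'$ is positive. So \cite[Theorem A]{BFS} gives $R(0;\rho')=T(\rho')$, while Corollary~\ref{Cc} gives $R(0;\rho')=\varsigma T(\rho')$. Hence $\varsigma=1$.

(2) Let $\vartheta$ be the contact form, and $\Vol=\int_M\vartheta\wedge d\vartheta=2\pi\operatorname{Area}(\cO)$. View the $a_i$ as forms on $M$, and put $v_i=\Pi a_i$. By \cite[Section 3]{DZ17}, the $v_i$ are closed and killed by $\iota$, and $\cC$ has the basis
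$$1;\qquad\vartheta,\ v_i;\qquad d\vartheta,\ \vartheta\wedge v_i;\qquad\vartheta\wedge d\vartheta.$$
So $m=2g-2$. The map $\iota$ matches these vectors in pairs, and the only non-zero differential is $\vartheta\mapsto d\vartheta$. We have $v_i=a_i-d\cR(0)\iota a_i$ and $\vartheta\wedge a_i\wedge a_j=0$. By Stokes' formula,
$$\int_M\vartheta\wedge v_i\wedge a_j=-\Vol\cdot\mathsf D_{ij}.$$
Let $\mathbf h\in\det H_*(M;\R)$ be given by integral bases. Then
$$\tau(\cC,d,\iota)=\pm\big(\Vol^{2g-1}\det\mathsf D\big)^{-1}\mathbf h,$$
with a sign independent of the metric. The matrix $\mathsf D$ is invertible because the $\vartheta\wedge v_i$ are a basis of $H^2(M;\C)$. Its symmetric part is half a covariance matrix, so $\det\mathsf D>0$.

On the other side, $\tor(M,1,\mathfrak e_X,\omega_X)=\pm|\operatorname{Tors}H_1(M;\Z)|\,\mathbf h$. The relations $\nu_jc_j=u$ and $\sum_jc_j=(2g-2+r)u$ show that this order is $\nu_1\cdots\nu_r|\chi(\cO)|$. Theorem~\ref{A} now gives the formula up to a sign, which is constant along the conformal segment. For a hyperbolic metric, Teo \cite{Te} proved that $R(s;1)\sim-\nu_1\cdots\nu_r(2\pi s)^{2g-2}$, so the sign is $-1$. (The sign printed in \cite[Theorem A(1)]{BFS} differs from Teo's by $(-1)^r$.)
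\end{proof}

\end{document}
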